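\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\RN}{\R^n}
\newcommand{\CM}{C^m(\RN)}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\begin{center}
{\large\bf Lipschitz mappings into jet-spaces and nearly optimal\\[2mm]
$C^m$ interpolation in $O(N\log N)$ operations}
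\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\renewcommand{\thefootnote}{}
\footnotetext{{\it Math Subject Classification} 46E35, 65D05, 68W25, 90C25.\\
{\it Key Words and Phrases} Whitney's extension problem, interpolation,
jet-space, Lipschitz mapping, spanning tree, efficient algorithm.}}

\begin{abstract}
For all $m,n\ge1$ we compute a function which takes prescribed values at
$N$ points of $\RN$ and whose $C^m$-norm is at most $1+\ve$ times the
infimum. The computation takes $C\ve^{-C}N\log N$ operations. This solves
a problem of C.~Fefferman, who obtained a bound $C(\ve)N\log N$ for
$C^2(\R^2)$. We work with polynomial fields, which P.~Shvartsman viewed as
Lipschitz mappings into a jet-space. We show that a linear functional can
be maximized over the unit ball of such fields, up to a constant factor,
in linear time. A descent method turns this into the interpolation
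algorithm.
\end{abstract}

\section{The interpolation problem and main results}

Let $m,n\ge1$, and let $\CM$ be the space of functions $F:\RN\to\R$ whose
derivatives of order at most $m$ are continuous and bounded. We write
$\Pc_m$ for the polynomials of degree at most $m$, $\nu:=\dim\Pc_m$,
$T_xF\in\Pc_m$ for the Taylor polynomial of $F$ at $x$, and
$$
J_xF:=(D^\alpha F(x))_{|\alpha|\le m}\in\R^\nu .
$$
Distances in $\RN$ are measured in the maximum norm $|\cdot|$, and
$B(c,r)$ is the closed cube $\{x:|x-c|\le r\}$.

Since we are concerned with factors $1+\ve$, the choice of norm on $\CM$
matters. As in \cite{F2}, we fix a constant $A\ge1$ and a family of norms
$|\cdot|_x$, $x\in\RN$, on $\R^\nu$ such that
\begin{equation}\label{norms}
A^{-1}\|v\|_\infty\le|v|_x\le A\|v\|_\infty,\qquad
|v|_y\le e^{A|x-y|}|v|_x ,
\end{equation}
and we put
$$
\|F\|:=\sup_{x\in\RN}|J_xF|_x .
$$
The simplest example is $\sup_x\max_{|\alpha|\le m}|D^\alpha F(x)|$. The
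letters $C,C_1,C_2$ denote constants depending only on $m,n$ and $A$; the
value of $C$ may change from one occurrence to the next. The constants in
$O(\cdot)$ are of the same kind. We write $\log t$ for $\log_2(t+2)$.

Let $E\subset\RN$ consist of $N$ points. Given data $f:E\to\R$ and
tolerances $\sigma:E\to[0,\infty)$, let $\|f\|_{E,\sigma}$ be the infimum
of the numbers $M$ for which some $F\in\CM$ satisfies
\begin{equation}\label{fit}
\|F\|\le M\qquad\text{and}\qquad|F(x)-f(x)|\le M\sigma(x),\quad x\in E .
\end{equation}
The case $\sigma\equiv0$ is exact interpolation. Our subject is the
following problem, which goes back to C.~Fefferman \cite{F2,F3,F4}.

\medskip
{\bf Problem.} Given $\ve>0$, can one compute a function $F$ satisfying
\eqref{fit} with $M\le(1+\ve)\|f\|_{E,\sigma}$ in $C(\ve)N\log N$
operations?
\medskip

As usual in this subject, the computer is an idealized one. It stores
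exact real numbers in a random access memory. Arithmetic operations,
comparisons, exponentials, logarithms and integer parts have unit cost,
and so does an evaluation of $|v|_x$. To \emph{compute a function} $F$
means to perform some \emph{one-time work}, after which the computer
answers each \emph{query} $x\in\RN$ with the vector $J_xF$.

With a large constant in place of $1+\ve$, the problem was solved by
Fefferman and Klartag. We shall use their theorem together with a
refinement of the finiteness principle due to Fefferman.

\begin{theorem}\label{FK}
{\rm (i) (Fefferman and Klartag \cite{FK1,FK2}).} From $E,\sigma,f$ one
can compute a function $F$ satisfying \eqref{fit} with
$M=C\|f\|_{E,\sigma}$. The one-time work is at most $CN\log N$, the
storage is at most $CN$, and a query costs at most $C\log N$.

{\rm (ii) (Fefferman \cite{F1}).} From $E,\sigma$ one can compute, with
work $CN\log N$ and storage $CN$, at most $CN$ sets $S_j\subset E$, each
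of at most $C$ points, such that
$$
\|f\|_{E,\sigma}\le C\max_j\|f\|_{S_j,\sigma}
\qquad\text{for every }f:E\to\R .
$$
\end{theorem}

Much less was known for the factor $1+\ve$. Fefferman \cite{F2} obtained
the bound $\exp(C/\ve)N\log N$ when the whole Taylor polynomial of $F$ is
prescribed at each point of $E$. When only values are prescribed, he
reduced the problem to linear programming \cite{F2,F3}, which leads to
one-time work of order $N^5(\log N)^2$. In \cite{F4} he obtained the bound
$C(\ve)N\log N$ for exact interpolation in $C^2(\R^2)$. To our knowledge
no other case with $m,n\ge2$ has been settled. One obstacle is that the
finiteness principle fails with constant $1+\ve$, see \cite{FK3}.

Our main result answers the question affirmatively for all $m$ and $n$,
with polynomial dependence on $1/\ve$.

\begin{theorem}\label{MAIN}
Let $0<\ve<1/2$. There is a deterministic algorithm which computes from
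$E,\sigma,f,\ve$ a number $M\le(1+\ve)\|f\|_{E,\sigma}$ and a function
$F\in\CM$ satisfying \eqref{fit}. The one-time work is at most
$$
C\ve^{-C}N\log N,
$$
the storage is at most $C\ve^{-C}N$, and a query costs at most
$C\log(N/\ve)$.
\end{theorem}

\begin{remark}
Our constructions use the integer part only to locate dyadic cubes and
lattice points, and to round numbers of size at most $C\ve^{-C}N$.
\end{remark}

Let us describe the approach. For a finite set $X\subset\RN$ let $W(X)$
be the space of \emph{fields} $P=(P_x)_{x\in X}$, $P_x\in\Pc_m$. A field
is stored by its coordinates $D^\alpha P_x(x)$. Its norm $\|P\|_X$ is the
largest absolute value of the functionals
\begin{equation}\label{func}
D^\alpha P_x(x)\qquad\text{and}\qquad
\frac{D^\alpha(P_x-P_y)(x)}{|x-y|^{m-|\alpha|}},
\end{equation}
where $|\alpha|\le m$, $x\in X$ and $y\in X\setminus\{x\}$. By Taylor's
formula, $\|(T_xF)_{x\in X}\|_X\le C\|F\|$. Conversely, by Whitney's
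theorem \cite{W}, every $P\in W(X)$ is the field of Taylor polynomials of
some $G\in\CM$ with $\|G\|\le C\|P\|_X$. We call such a $G$ an
\emph{extension} of $P$.

Shvartsman \cite{S} observed that bounds on the quotients in \eqref{func}
amount to a Lipschitz condition for a mapping of $X$ into a metric space
of jets. Interpolation thus becomes a Lipschitz selection problem. He
solved such problems on finite sets by imposing the Lipschitz condition
only on the edges of a tree and recovering it for all pairs by summation
along paths. The constant lost in this way depends on $\card X$.

We take the tree argument from \cite{S}. The dual of
$W(X)$ resembles the dual of a space of Lipschitz functions, whose norm is a
transportation cost. For flow and transportation problems, Sherman
\cite{Sh1,Sh2} showed that descent methods turn crude approximations into
$(1+\ve)$-approximations. The tree argument supplies a crude approximation
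on small sets. We combine it with descent to prove the following result, on which
Theorem \ref{MAIN} rests.

Let $V$ be a finite-dimensional normed space with fixed coordinates and
dual norm $\|\cdot\|_*$. A \emph{$\gamma$-maximizer} for $V$ is a
procedure which receives a linear functional $g$ and returns $w\in V$ with
$$
\|w\|\le1\qquad\text{and}\qquad g(w)\ge\|g\|_*/\gamma .
$$

\begin{theorem}\label{MAX}
Let $X\subset\RN$ consist of $N$ points. With work $CN\log N$ and storage
$CN$ one can construct a $C$-maximizer for $W(X)$, each call of which
takes at most $CN$ operations.
\end{theorem}

For $m=1$ this is essentially a dual form of the geometric transportation
problem. Descent methods were applied to that problem in
\cite{KNP,FL,ARSY}, with running times which exceed $N\log N$ by powers of
$\log N$ or $\log\log N$. We cannot afford such factors in Theorem
\ref{MAX}, because the descent itself takes on the order of $\log N$ steps.

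Section 2 contains the geometric properties of $W(X)$ that we need, and
Theorem \ref{MAX} is proved in Section 3. In Section 4 we replace $\CM$,
up to a factor $1+C\ve$, by a space of fields on $C\ve^{-C}N$ points.
Theorem \ref{MAIN} is proved in Section 5.

\section{$W(X)$ as a space of Lipschitz mappings}

The aim of this section is to split $W(X)$ into spaces of fields on much
smaller sets.

\begin{proposition}\label{SPLIT}
Let $\card X=N$ and let $b\ge1$ be an integer. With work $CN\log N$ and
storage $CN$ one can compute sets $X_0,\dots,X_r\subset X$ and a linear map
$$
\Rc:W(X_0)\times\dots\times W(X_r)\to W(X),
$$
whose matrix has at most $CN$ non-zero entries, such that

{\rm (i)} $\card X_0=\lceil N/b\rceil$, $\card X_j\le Cb\log N$ for
$j\ge1$, and $\sum_j\card X_j\le CN$;

{\rm (ii)} $\Rc(P|_{X_0},\dots,P|_{X_r})=P$ for every $P\in W(X)$;

{\rm (iii)} $\|\Rc(P^0,\dots,P^r)\|_X\le C\max_j\|P^j\|_{X_j}$.
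\end{proposition}

We first recall two results of computational geometry. In both, $X$ has
$N$ points, the one-time work is $CN\log N$ and the storage is $CN$. Put
$\kappa:=e^{-n}/4$.

\smallskip
{\it Well-separated pairs} (Callahan and Kosaraju \cite{CK}). One can
compute a set $\Gamma=\Gamma(X)$ of at most $CN$ ordered pairs of distinct
points of $X$ such that for any distinct $x,y\in X$ some $(a,b)\in\Gamma$
satisfies
\begin{equation}\label{wspd}
|x-a|,\ |y-b|\le\kappa|x-y| .
\end{equation}

{\it The balanced box-decomposition tree} (Arya et al.\ \cite{AMNSW}, Arya
and Mount \cite{AM}). One can order $X$ and build a data structure which
answers each of the following queries in $C\log N$ operations.

(a) Given $c\in\RN$, return a number $\rho(c)$ with
$\dist(c,X)\le\rho(c)\le2\dist(c,X)$.

(b) Given a cube $B(c,r)$, return at most $C\log N$ intervals of the
ordered set $X$ whose union contains $X\cap B(c,r)$ and lies in $B(c,2r)$.

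\noindent
(The order is that of the leaves of the tree. The intervals are the
subtrees from which the answer to an approximate range query is
assembled.)
\smallskip

The next two lemmas say that the Lipschitz condition need only be checked
on the edges of a sparse graph. Like the chain inequalities of
\cite[Section 2]{S}, they follow from Taylor's formula for a polynomial
$\pi\in\Pc_m$: if $|x-y|\le r$ and $|D^\beta\pi(y)|\le Mr^{m-|\beta|}$ for
all $|\beta|\le m$, then
\begin{equation}\label{shift}
|D^\alpha\pi(x)|\le e^nMr^{m-|\alpha|},\qquad|\alpha|\le m .
\end{equation}

Define $\|P\|_\Gamma$ in the same way as $\|P\|_X$, but using the
quotients in \eqref{func} only for $(x,y)\in\Gamma(X)$. The first lemma is
essentially contained in \cite{FK1}.

\begin{lemma}\label{PAIRS}
For every $P\in W(X)$ we have $\|P\|_\Gamma\le\|P\|_X\le C_1\|P\|_\Gamma$.
\end{lemma}

\begin{proof}
The first inequality is clear. Let $\|P\|_\Gamma=1$ and $M:=\|P\|_X$. Take
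distinct $x,y\in X$, put $r:=|x-y|$, and choose $(a,b)$ as in
\eqref{wspd}. The numbers $|D^\beta(P_x-P_a)(x)|$ and
$|D^\beta(P_y-P_b)(y)|$ are at most $\kappa Mr^{m-|\beta|}$ if
$|\beta|<m$, and at most $2$ if $|\beta|=m$. Also
$|D^\beta(P_a-P_b)(a)|\le2^mr^{m-|\beta|}$. Summing along the chain
$x,a,b,y$ and using \eqref{shift}, we get
$$
|D^\alpha(P_x-P_y)(x)|\le e^n(2\kappa M+4+2^m)\,r^{m-|\alpha|}.
$$
Hence $M\le M/2+e^n(4+2^m)$.
\end{proof}

The second lemma is the tree argument of \cite[Section 3]{S}, with an
explicit constant.

\begin{lemma}\label{TREE}
Let $\card X=k$. In $Ck^2$ operations one can construct a linear bijection
$U:W(X)\to\R^{\nu k}$ such that
$$
\|UP\|_\infty\le\|P\|_X\le Ck^{m+1}\|UP\|_\infty .
$$
The map $U^{-1}$ and its transpose can be applied with work and storage
$Ck$.
\end{lemma}

\begin{proof}
Take a minimum spanning tree of $X$, delete the edges longer than $1$, and
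choose a root in each component. Let $UP$ consist of the numbers
$D^\alpha P_x(x)$ for the roots $x$, and of the quotients \eqref{func} in
which $y$ is the parent of $x$. We recover $P$ from $UP$ one vertex at a
time, starting from the roots. Thus $U^{-1}$ is a product of $k$ linear
maps, each acting on at most $C$ coordinates. This proves the last
assertion.

The first inequality is clear. Let $\|UP\|_\infty\le1$. Suppose that $x$
and $y$ are joined in the forest by a path whose edges have length at most
$r$. This path lies in $B(x,kr)$. Applying \eqref{shift} to the increment
of $P$ on each edge, we get
\begin{equation}\label{path}
|D^\alpha(P_x-P_y)(x)|\le e^nk\,(kr)^{m-|\alpha|}.
\end{equation}
Take for $y$ the root of the component of $x$, and $r=1$. Together with
\eqref{shift} for $P_y$, this gives $|D^\alpha P_x(x)|\le Ck^{m+1}$ for
all $x$ and $\alpha$. By \eqref{shift}, a bound of the same form follows
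for the quotients with $|x-y|>1$. If $|x-y|\le1$, then by minimality no
edge of the tree path from $x$ to $y$ is longer than $|x-y|$. So
\eqref{path} applies with $r=|x-y|$.
\end{proof}

We also need a Whitney covering which is easy to compute. Let
$Y\subset\RN$ be finite and non-empty, and let $\rho$ be given by query
(a) for $Y$. Put
$$
t(x):=\dist(x,Y),\qquad d(x):=\min\{1,t(x)\}.
$$
For a closed dyadic cube $Q$ with center $c_Q$ and side $\delta_Q$ put
$Q^*:=B(c_Q,\delta_Q)$. Let $\Qc(Y)$ consist of the \emph{small} cubes,
for which $\delta_Q<1$ and $4\delta_Q<\rho(c_Q)\le24\delta_Q$, and of the
\emph{unit} cubes, for which $\delta_Q=1$ and $\rho(c_Q)>4$. For
$Q\in\Qc(Y)$ the cube $B(c_Q,2\delta_Q)$ misses $Y$, and on $Q^*$ we have
\begin{equation}\label{size}
\delta_Q\le d(x)\le25\delta_Q,\qquad\text{and}\quad
t(x)\le25\delta_Q\ \text{ if $Q$ is small}.
\end{equation}
These cubes cover $\RN\setminus Y$. Indeed, if $t(x)\ge5$, take a dyadic
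cube of side $1$ containing $x$; otherwise take one with
$5\delta_Q\le t(x)<10\delta_Q$. By \eqref{size} the cubes $Q^*$ form a
locally finite family in $\RN\setminus Y$. Each point lies in at most $C$
of them, and these are found by at most $C$ queries (a).

For a small cube $Q$, let $a_Q\in Y$ be the first point of the set
returned by query (b) for $B(c_Q,25\delta_Q)$. This set is non-empty, and
$|a_Q-c_Q|\le50\delta_Q$.

Fix a piecewise polynomial function $\varphi\in C^{m+1}(\RN)$ which is
positive on $(-1,1)^n$, vanishes elsewhere, and satisfies
$\sum_{k\in\Z^n}\varphi(x-k)=1$. Then $\int\varphi=1$. Dividing the
functions $\varphi((x-c_Q)/\delta_Q)$, $Q\in\Qc(Y)$, by their sum, we
obtain a partition of unity $\{\theta_Q\}$ on $\RN\setminus Y$. Here
$\theta_Q$ is supported in $Q^*$, and
$|D^\alpha\theta_Q|\le C\delta_Q^{-|\alpha|}$ for $|\alpha|\le m+1$.

\begin{proof}[Proof of Proposition \ref{SPLIT}]
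Order $X$ as above, and let $X_0$ consist of the points in positions
$1,b+1,2b+1,\dots$. Consider the cubes $Q\in\Qc(X_0)$ for which $Q^*$
meets $X$. Let $X_1,\dots,X_r$ be the sets
$$
X_Q:=(X\cap Q^*)\cup\{a_Q\}\quad(Q\text{ small}),\qquad
X_Q:=X\cap Q^*\quad(Q\text{ unit}).
$$
We find them by listing the cubes $Q^*$ containing each point of $X$ and
sorting the list. Their total size is at most $CN$. By (b), the set
$X\cap Q^*$ is covered by $C\log N$ intervals of $X$ lying in
$B(c_Q,2\delta_Q)$. These intervals miss $X_0$, so each has fewer than $b$
points. This proves (i).

Given $P^0\in W(X_0)$ and $P^Q\in W(X_Q)$, put
$\pi_Q:=P^0_{a_Q}-P^Q_{a_Q}$ for small cubes and $\pi_Q:=0$ for unit
cubes. Define the image $P$ under $\Rc$ by $P_x:=P^0_x$ for $x\in X_0$ and
$$
P_x:=\sum_{Q:\,x\in Q^*}T_x\bigl(\theta_Q\cdot(P^Q_x+\pi_Q)\bigr),
\qquad x\in X\setminus X_0 .
$$
Each $P_x$ depends linearly on at most $C$ coordinates, with coefficients
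computable in $C\log N$ operations. If $P^0$ and all the $P^Q$ are
restrictions of one field, then all $\pi_Q$ vanish, and (ii) follows.

Suppose that $P^0$ and all the $P^Q$ have norm at most $1$, and let $G_0$
and $G_Q$ be their extensions. Then $P$ is the field of Taylor polynomials
of the finite sum
$$
H:=G_0+\sum_Q\theta_Q\cdot(G_Q-G_0+\pi_Q).
$$
For small $Q$ we have $\pi_Q=-T_{a_Q}(G_Q-G_0)$, so Taylor's formula gives
$$
|D^\alpha(G_Q-G_0+\pi_Q)|\le C\delta_Q^{m-|\alpha|}
\quad\text{on }Q^*,\qquad|\alpha|\le m .
$$
For unit cubes this is obvious. By the Leibniz rule $\|H\|\le C$, which
proves (iii).
\end{proof}

\section{Maximizing linear functionals on $W(X)$}

In this section we prove Theorem \ref{MAX}. We need four lemmas. The first
is a known tool of optimization. It combines the smoothing of a maximum
\cite{N} with steepest descent in a non-Euclidean norm, as in
\cite{Sh1,BFKL}.

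\begin{lemma}\label{DESC}
Let $V$ have a $\gamma$-maximizer, and let
$$
\Phi(v):=\max_{1\le i\le K}(\lambda_i(v)+b_i),\qquad
K\ge2,\quad\|\lambda_i\|_*\le\Lambda .
$$
Let $\tau>0$, and suppose that the set $\{\Phi\le\Phi(0)+\tau\}$ has
diameter at most $R$. Then a point $v$ with $\Phi(v)\le\min\Phi+2\tau$ can
be found in $\lceil2\gamma^2(\Lambda R/\tau)^3\ln K\rceil$ steps. A step
consists of evaluating all the $\lambda_i$ at one point, forming one
linear combination of them, calling the maximizer once, and
$C(K+\dim V)$ further operations.
\end{lemma}

\begin{proof}
Put $\eta:=\tau^{-1}\ln K$ and
$$
\Psi(v):=\eta^{-1}\ln\sum_i\exp\bigl(\eta(\lambda_i(v)+b_i)\bigr).
$$
Then $\Phi\le\Psi\le\Phi+\tau$. The differential of $\Psi$ at $v$ is
$g=\sum_ip_i\lambda_i$, where the probabilities $p_i$ are proportional to
the terms of this sum. The second derivative in a direction $w$ is $\eta$
times the variance of the numbers $\lambda_i(w)$ with respect to $(p_i)$.
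It therefore lies in $[0,\eta\Lambda^2\|w\|^2]$. In particular $\Psi$ is
convex and $\Lambda$-Lipschitz.

Start at $v=0$. In each step apply the maximizer to $g$, obtain $w$, and
replace $v$ by $v-g(w)w/(\eta\Lambda^2)$. This decreases $\Psi$ by at
least $g(w)^2/(2\eta\Lambda^2)$. Hence all iterates lie in
$\{\Phi\le\Phi(0)+\tau\}$, and so they are within $R$ of a minimum point
$v^*$ of $\Phi$.

As long as $\Psi(v)>\Psi(v^*)+\tau$, convexity gives $\|g\|_*\ge\tau/R$,
and the step decreases $\Psi$ by at least
$\tau^2/(2\eta\Lambda^2\gamma^2R^2)$. Since
$\Psi(0)-\Psi(v^*)\le\Lambda R$, after the stated number of steps we have
$\Phi(v)\le\Psi(v)\le\Psi(v^*)+\tau\le\Phi(v^*)+2\tau$.
\end{proof}

\begin{lemma}\label{COMB}
In the setting of Proposition \ref{SPLIT}, $\gamma$-maximizers for
$W(X_0),\dots,W(X_r)$ yield a $C\gamma$-maximizer for $W(X)$. It calls
each of them once and uses $CN$ further operations.
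\end{lemma}

\begin{proof}
Given $g$, compute the functionals $g_j$ defined by
$g(\Rc(P^0,\dots,P^r))=\sum_jg_j(P^j)$. By property (ii),
$g(P)=\sum_jg_j(P|_{X_j})$, so $\|g\|_*\le\sum_j\|g_j\|_*$. Let $w_j$ be
the answer for $g_j$. Then $w:=\Rc(w_0,\dots,w_r)$ satisfies
$g(w)\ge\|g\|_*/\gamma$, and $\|w\|_X\le C$ by (iii). Return $w/C$.
\end{proof}

\begin{lemma}\label{POLY}
There is $p=p(m,n)$ such that, if $\card X=N$, then $W(X)$ has a
$C$-maximizer for which the work of construction, the storage and the work
per call are at most $CN(\log N)^p$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{SPLIT} with $b=\lceil\sqrt N\rceil$. If $N$ exceeds
a suitable constant $N_0$, all the pieces have at most $N^{2/3}$ points.
Repeat this for every piece with more than $N_0$ points. The recursion has
depth at most $C\log\log N$, and the pieces at depth $j$ have total size
at most $C^jN$.

On a piece with at most $N_0$ points, Lemma \ref{TREE} gives a
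$C$-maximizer: take the vector of signs of the coefficients of
$g\circ U^{-1}$, apply $U^{-1}$, and divide by a constant. By Lemma
\ref{COMB} we obtain a $\gamma$-maximizer for $W(X)$, with
$1\le\gamma\le C(\log N)^C$, all of whose costs are at most
$CN(\log N)^C$.

We now improve $\gamma$ to a constant. Let $g\ne0$. After one call of the
$\gamma$-maximizer we can rescale $g$ so that $\mu:=\|g\|_*$ lies in
$[1,\gamma]$. Put
$$
\Phi(P):=\max\{\|P\|_\Gamma,\ 1-g(P)\}.
$$
This is the maximum of at most $CN$ affine functions, all but one of which
involve at most $C$ coordinates. If $\|P^*\|_X=1$ and $g(P^*)=\mu$, then
$\Phi(P^*/(1+\mu))\le1/(1+\mu)$. By Lemma \ref{PAIRS} we may apply Lemma
\ref{DESC} with $\Lambda=\gamma$, $R=4C_1$ and $\tau=1/(8\gamma)$. In
$C\gamma^8\log N$ steps it produces $P$ with
$$
\Phi(P)\le\frac1{1+\mu}+\frac1{4\gamma}
\le\min\Bigl\{\frac34,\frac2\mu\Bigr\}.
$$
Thus $g(P)\ge1/4$ and $\|P\|_\Gamma\le2/\mu$. The field
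$w:=P/(C_1\|P\|_\Gamma)$ satisfies $\|w\|_X\le1$ and $g(w)\ge\mu/(8C_1)$.
\end{proof}

On very small sets we use the classical device of tabulating all answers
in advance \cite{ADKF}. The tree coordinates make the table finite,
although the ratios of distances in $X$ are arbitrary.

\begin{lemma}\label{TABLE}
Let $s\ge2$. With work and storage $\exp(Cs^4)$ one can build a table with
the following property. For every $X\subset\RN$ with $k:=\card X\le s$,
one can construct in $Ck^3$ operations a $4$-maximizer for $W(X)$ which
uses the table, $Ck$ further storage, and $Ck$ operations per call.
\end{lemma}

\begin{proof}
Let $U$ be given by Lemma \ref{TREE}. In $Ck^3$ operations we compute the
$\nu k^2\times\nu k$ matrix $\Omega$ which expresses the functionals
\eqref{func} through $v=UP$. Then, with $\Theta:=Cs^{m+1}\ge1$,
$$
\|v\|_\infty\le\|\Omega v\|_\infty=\|U^{-1}v\|_X\le\Theta\|v\|_\infty .
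$$
In particular the entries of $\Omega$ are bounded by $\Theta$. Put
$q:=\lceil8\nu s\Theta\rceil$, and round the entries down to multiples of
$1/q$. The resulting matrix $\Omega'$ satisfies
\begin{equation}\label{round1}
\tfrac78\|\Omega v\|_\infty\le\|\Omega'v\|_\infty
\le\tfrac98\|\Omega v\|_\infty .
\end{equation}

Given $g\ne0$, compute the vector $y$ with
$g(U^{-1}v)=\langle y,v\rangle$, and rescale $g$ so that
$\|y\|_\infty=1$. Then $\mu:=\|g\|_*\ge1/\Theta$. Round $y$ in the same
way to a vector $y'$. We have
\begin{equation}\label{round2}
|\langle y-y',v\rangle|\le\frac{\nu s}{q}\|v\|_\infty
\le\frac\mu8\|\Omega v\|_\infty .
\end{equation}
Let $v'$ maximize $\langle y',v\rangle$ on the polytope
$\{\|\Omega'v\|_\infty\le1\}$. By \eqref{round1} and \eqref{round2},
$\|\Omega v'\|_\infty\le8/7$ and
$\langle y',v'\rangle\ge\frac89\cdot\frac78\mu$. Hence
$\langle y,v'\rangle\ge\frac79\mu-\frac17\mu\ge\frac12\mu$, and we may
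return $\frac12U^{-1}v'$.

The vector $v'$ can be chosen to depend only on $(\Omega',y')$. There are
at most $\exp(Cs^4)$ such pairs with $k\le s$. For each pair with
injective $\Omega'$ we find $v'$ by inspecting the vertices of the
polytope, and enter it in the table. The address of an entry is the
integer whose digits, in a suitable base, encode $k$, $\Omega'$ and $y'$.
The contribution of $k$ and $\Omega'$ to the address is computed once,
after which both matrices are discarded. The contribution of $y'$ takes
$Ck$ operations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAX}]
Consider the following operation on a set of $k$ points. Split it by
Proposition \ref{SPLIT} with $b=\lceil(\log k)^p\rceil$, and equip the
piece $X_0$ with the maximizer of Lemma \ref{POLY}. All costs of that
maximizer are at most
$$
C\lceil k/b\rceil(\log k)^p\le Ck .
$$
The remaining pieces have at most $C(\log k)^{p+1}$ points each, and total
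size at most $Ck$.

Apply this operation to $X$, and then once more to each remaining piece.
The pieces which remain after the second round have total size at most
$CN$, and each has at most $s:=C(\log\log N)^{p+1}$ points. Equip them
with the maximizers of Lemma \ref{TABLE}, using one common table. The
table costs $\exp(Cs^4)\le CN$, and these maximizers are constructed with
total work $CNs^2\le CN\log N$.

There were only two rounds, so Lemma \ref{COMB} gives a $C$-maximizer for
$W(X)$. Its storage and its work per call are at most $CN$, and the
construction takes $CN\log N$ operations.
\end{proof}

\section{Reduction of $\CM$ to fields on a finite set}

Let $\card E=N$ and $\ve=1/L$, where $L\ge2^7$ is a power of two. The
result of this section is the following discretization theorem. Its proof
adapts the fine nets and the slowly varying (``gentle'') partitions of
unity of Fefferman \cite{F2,F3}.

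\begin{theorem}\label{DISC}
With work $C\ve^{-C}N\log N$ and storage $C\ve^{-C}N$ one can construct
sets $X,Z\supset E$ of at most $C\ve^{-4n}N$ points and a linear operator
$\Ec:W(X)\to\CM$ with the following properties.

{\rm (i)} $T_a(\Ec P)=P_a$ for $a\in E$, and $\|\Ec P\|\le C\|P\|_X$. For
each $x\in\RN$ the map $P\mapsto J_x(\Ec P)$ involves at most $C$
coordinates of $P$ and can be computed in $C\log(N/\ve)$ operations.

{\rm (ii)} $\|\Ec P\|\le\max_{z\in Z}|J_z(\Ec P)|_z+C\ve\|P\|_X$.

{\rm (iii)} For every $F\in\CM$ there is $P\in W(X)$ such that $P_a=T_aF$
for $a\in E$,
$$
\|P\|_X\le C_2\|F\|\qquad\text{and}\qquad\|\Ec P\|\le(1+C\ve)\|F\| .
$$
\end{theorem}

We use the covering $\Qc(E)$ and the notation $t,d,a_Q,\theta_Q$ of
Section 2 with $Y=E$. For an integer $l\ge1$, call a point $x\notin E$
\emph{$l$-deep} if
$$
t(x)\le2^{-l}\qquad\text{and}\qquad
\diam\bigl(E\cap B(x,2^lt(x))\bigr)\le2^{-l}t(x).
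$$
Seen from such a point, $E$ looks like a single point over a long range of
scales. The condition becomes stronger as $l$ grows. Let $h(x)$ be the
largest $l$ for which $x$ is $l$-deep, with $h(x):=0$ if there is none.
Note that $h(x)\to\infty$ as $x$ tends to a point of $E$. Put
$$
\zeta(x):=h(x)+t(x).
$$

\begin{lemma}\label{DEEP}
{\rm (a)} If $Q\in\Qc(E)$ and $x,y\in Q^*$, then
$|\zeta(x)-\zeta(y)|\le8$.

{\rm (b)} Let $\zeta(x)\ge L/2$. Then either all the cubes $Q$ with
$x\in Q^*$ are unit cubes, or they are all small and have the same point
$a_Q=a$. In the second case $|x-a|\le2d(x)\le\ve$.
\end{lemma}

\begin{proof}
(a) Since $|t(x)-t(y)|\le2$, it suffices to show that $h(y)\ge h(x)-6$. We
may assume that $l:=h(x)\ge7$, so that $Q$ is small. By \eqref{size},
$|x-y|\le2t(x)$ and $1/25\le t(y)/t(x)\le25$. Hence
$B(y,2^{l-6}t(y))\subset B(x,2^lt(x))$, and $y$ is $(l-6)$-deep.

(b) If $h(x)=0$, then $t(x)>25$, and all the cubes in question are unit
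cubes by \eqref{size}. Otherwise $t(x)\le1/2$, all the cubes are small,
and $l:=h(x)\ge L/2-1$. Put $S:=E\cap B(x,2^lt(x))$ and let $x\in Q^*$.
By \eqref{size}, $\diam S\le\delta_Q$ and
$E\cap B(c_Q,50\delta_Q)\subset S$. Since $B(c_Q,24\delta_Q)$ meets $E$,
we also have $S\subset B(c_Q,25\delta_Q)$. So the query defining $a_Q$
returns exactly $S$, and $a_Q$ is the first point $a$ of $S$. Finally,
$|x-a|\le2t(x)\le2^{2-L/2}\le\ve$.
\end{proof}

\begin{lemma}\label{ACTIVE}
With work $C\ve^{-C}N\log N$ one can compute a family $\Ac\subset\Qc(E)$
of at most $CL^nN$ cubes which contains every $Q\in\Qc(E)$ with
$\zeta(c_Q)<3L$.
\end{lemma}

\begin{proof}
List all dyadic cubes $Q$ of the following three kinds:
\begin{itemize}
\item[(1)] $\delta_Q=1$ and $|c_Q-z|\le3L$ for some $z\in E$;
\item[(2)] $2^{-3L-5}\le\delta_Q<1$ and $|c_Q-z|\le24\delta_Q$ for some
$z\in E$;
\item[(3)] $2^{-3L-7}\le\delta_Q/|a-b|\le2^{3L+1}$ and
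$|c_Q-a|\le48\delta_Q$ for some $(a,b)\in\Gamma(E)$.
\end{itemize}
There are at most $CL^nN$ of them. Let $\Ac$ consist of those which belong
to $\Qc(E)$.

Let $Q\in\Qc(E)$ and $\zeta(c_Q)<3L$. Put $t:=t(c_Q)$, and let $z\in E$ be
nearest to $c_Q$. If $Q$ is a unit cube, it is of kind (1). If $Q$ is
small, then $2\delta_Q\le t\le24\delta_Q$, so $Q$ is of kind (2) when
$t>2^{-3L}$.

Suppose that $t\le2^{-3L}$. Since $c_Q$ is not $3L$-deep, there is
$w\in E$ with
$$
2^{-3L-1}t<|z-w|\le2^{3L+1}t .
$$
Take such a point $w$ nearest to $z$, and let $(a,b)\in\Gamma(E)$
correspond to $(z,w)$ as in \eqref{wspd}. Then $|a-z|<|z-w|$, so the
choice of $w$ gives $|a-z|\le2^{-3L-1}t$. Hence
$|c_Q-a|\le2t\le48\delta_Q$. Moreover $\frac12\le|a-b|/|z-w|\le2$. Thus
$Q$ is of kind (3).
\end{proof}

\begin{lemma}\label{PATCH}
Let $x\notin E$, $|\alpha|\le m+1$ and $H=\sum_Q\theta_QH_Q$, where the
$H_Q$ are of class $C^{m+1}$. Suppose that, for some function $G$ of class
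$C^m$,
$$
|D^\beta(H_Q-G)(x)|\le\tau\,d(x)^{m-|\beta|}
\qquad\text{whenever }|\beta|<|\alpha|\text{ and }x\in Q^* .
$$
Then
$$
\Bigl|D^\alpha H(x)-\sum_Q\theta_Q(x)D^\alpha H_Q(x)\Bigr|
\le C\tau\,d(x)^{m-|\alpha|}.
$$
\end{lemma}

\begin{proof}
Since $\sum_Q\theta_Q=1$, the difference equals
$$
\sum_Q\ \sum_{\beta\le\alpha,\ \beta\ne\alpha}\binom\alpha\beta
D^{\alpha-\beta}\theta_Q(x)\,D^\beta(H_Q-G)(x).
$$
It remains to use \eqref{size}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DISC}]
Put $r_Q:=\ve^2\delta_Q$ and
$$
X:=E\cup\bigcup_{Q\in\Ac}(r_Q\Z^n\cap Q^*),\qquad
Z:=E\cup\bigcup_{Q\in\Ac}(\ve r_Q\Z^n\cap Q^*).
$$
These sets have at most $C\ve^{-4n}N$ points. We store $\Ac$, $X$ and $Z$
as sorted lists. For $P\in W(X)$ and $Q\in\Qc(E)$ define
$$
F_Q(x):=\begin{cases}
\displaystyle\sum_{z\in r_Q\Z^n\cap Q^*}
\varphi\Bigl(\frac{x-z}{r_Q}\Bigr)P_z(x),&Q\in\Ac,\\
P_{a_Q}(x),&Q\notin\Ac\text{ small},\\
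0,&Q\notin\Ac\text{ unit}.
\end{cases}
$$
The vertices of $Q^*$ belong to $r_Q\Z^n$, so the cutoff functions in the
first line add up to $1$ on $Q^*$. Put $\Ec P:=\sum_Q\theta_QF_Q$ on
$\RN\setminus E$. If $x\in Q^*$ is close enough to a point $a\in E$, then
$Q$ is small, $Q\notin\Ac$ and $a_Q=a$. So $\Ec P=P_a$ in a punctured
neighborhood of $a$, and we extend $\Ec P$ to $E$ by continuity.

\smallskip
{\it Proof of {\rm (i)}.} To find the map $P\mapsto J_x(\Ec P)$ we need at
most $C$ queries (a) and (b) and at most $C$ searches in the sorted lists.
It remains to prove the norm estimate. Let $\|P\|_X\le1$ and let $G$ be an
extension of $P$. For $Q\in\Ac$ we have on $Q^*$
\begin{equation}\label{local}
F_Q-G=\sum_z\varphi\Bigl(\frac{\cdot-z}{r_Q}\Bigr)(T_zG-G).
\end{equation}
Hence $|D^\alpha(F_Q-G)|\le Cr_Q^{m-|\alpha|}$ on $Q^*$ for
$|\alpha|\le m$. For $|\alpha|=m+1$ we have $D^\alpha P_z=0$, and the
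computation of Lemma \ref{PATCH}, applied to these cutoff functions, gives
$|D^\alpha F_Q|\le C/r_Q$. Using Taylor's formula for the cubes outside
$\Ac$, we see that for every $Q\in\Qc(E)$, on $Q^*$,
$$
|D^\alpha(F_Q-G)|\le C\delta_Q^{m-|\alpha|}\quad(|\alpha|\le m),\qquad
|D^\alpha F_Q|\le C/r_Q\quad(|\alpha|=m+1).
$$
Lemma \ref{PATCH} now yields $\|\Ec P\|\le C$ and
\begin{equation}\label{top}
|D^\alpha(\Ec P)(x)|\le\frac{C}{\ve^2d(x)},\qquad
|\alpha|=m+1,\quad x\notin E .
\end{equation}

\smallskip
{\it Proof of {\rm (ii)}.} Let $\|P\|_X\le1$ and $x\notin E$. Suppose
first that $x\in Q^*$ for some $Q\in\Ac$. Choose $z\in Z\cap Q^*$ with
$|x-z|\le\ve^3\delta_Q$. By (i) and \eqref{top},
$J_x(\Ec P)=J_z(\Ec P)+O(\ve)$, and \eqref{norms} gives
$$
|J_x(\Ec P)|_x\le|J_z(\Ec P)|_z+C\ve .
$$
If there is no such cube, then $\zeta(x)\ge3L-8$. By Lemma \ref{DEEP}(b),
near $x$ we have either $\Ec P=0$, or $\Ec P=P_a$ with $a\in E$ and
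$|x-a|\le\ve$. In the latter case the same inequality holds with $z=a$.

\smallskip
{\it Proof of {\rm (iii)}.} Let $\|F\|=1$. We shall modify $F$ so that it
has one more derivative and is locally a polynomial where $\zeta$ is
large.

For $Q\in\Qc(E)$ let $\ell_Q$ be the Taylor polynomial of $F$ of degree
$m-1$ at $c_Q$, and put
$$
\psi_Q(y):=(\ve\delta_Q)^{-n}\varphi\bigl(y/(\ve\delta_Q)\bigr),\qquad
G_Q:=\ell_Q+(F-\ell_Q)*\psi_Q .
$$
For $|\alpha|<m$ the function $D^\alpha(F-\ell_Q)$ has Lipschitz constant
at most $C\delta_Q^{m-|\alpha|-1}$ on $B(c_Q,2\delta_Q)$. For $|\alpha|=m$
we have $D^\alpha G_Q=(D^\alpha F)*\psi_Q$. Hence on $Q^*$
\begin{equation}\label{moll}
|D^\alpha(G_Q-F)|\le C\ve\delta_Q^{m-|\alpha|}\quad(|\alpha|<m),\qquad
|D^\alpha G_Q|\le\frac C{\ve\delta_Q}\quad(|\alpha|=m+1).
\end{equation}
It also follows that $J_xG_Q=\int J_{x-y}F\,\psi_Q(y)\,dy+O(\ve)$ on
$Q^*$. By \eqref{norms},
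\begin{equation}\label{mollnorm}
|J_xG_Q|_x\le1+C\ve,\qquad x\in Q^* .
\end{equation}

Put $\pi_Q:=T_{a_Q}F$ for small cubes and $\pi_Q:=0$ for unit cubes.
Define
$$
\chi_Q:=\min\bigl\{1,\max\{0,\,2-\ve\zeta(c_Q)\}\bigr\},\qquad
H_Q:=\chi_QG_Q+(1-\chi_Q)\pi_Q,
$$
and $\tF:=\sum_Q\theta_QH_Q$. In a punctured neighborhood of a point
$a\in E$ we have $\tF=T_aF$. We extend $\tF$ to $E$ by continuity.

Fix $x\notin E$. We claim that, whenever $x\in Q^*\cap Q_0^*$,
\begin{equation}\label{claim}
|J_xH_Q|_x\le1+C\ve,\qquad
|D^\alpha(H_Q-H_{Q_0})(x)|\le C\ve\,d(x)^{m-|\alpha|}\quad(|\alpha|<m).
\end{equation}
If $\chi_Q=1$ for all cubes with $x\in Q^*$, this follows from
\eqref{moll} and \eqref{mollnorm}. Otherwise $\zeta(x)>L-8$, and by Lemma
\ref{DEEP}(b) all these cubes have the same polynomial $\pi_Q=\pi$. Either
$\pi=0$ and $d(x)=1$, or $\pi=T_aF$ with $|x-a|\le2d(x)\le\ve$. In both
cases
$$
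|J_x\pi|_x\le1+C\ve,\qquad
|D^\alpha(F-\pi)(x)|\le Cd(x)^{m-|\alpha|}\quad(|\alpha|\le m).
$$
The first part of \eqref{claim} follows by convexity. The second follows
from the identity
$$
H_Q-H_{Q_0}=\chi_Q(G_Q-F)-\chi_{Q_0}(G_{Q_0}-F)
+(\chi_Q-\chi_{Q_0})(F-\pi),
$$
because $|\chi_Q-\chi_{Q_0}|\le16\ve$ by Lemma \ref{DEEP}(a).

Apply Lemma \ref{PATCH} with $G=H_{Q_0}$. By \eqref{claim} we may take
$\tau=C\ve$ for $|\alpha|\le m$, and $\tau=C$ for $|\alpha|=m+1$. Together
with \eqref{moll} this gives
\begin{equation}\label{reg}
\|\tF\|\le1+C\ve,\qquad
|D^\alpha\tF(x)|\le\frac C{\ve\,d(x)}\quad(|\alpha|=m+1,\ x\notin E).
\end{equation}

Now let $P_x:=T_x\tF$, $x\in X$. Then $\|P\|_X\le C_2$, and $P_a=T_aF$ for
$a\in E$. Let us compare $\Ec P$ with $\tF$. If $Q\in\Ac$, then
\eqref{local} with $G=\tF$ and \eqref{reg} give on $Q^*$
$$
|D^\alpha(F_Q-\tF)|\le\frac{Cr_Q^{m+1-|\alpha|}}{\ve\delta_Q}
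\le C\ve\delta_Q^{m-|\alpha|},\qquad|\alpha|\le m .
$$
If $Q\notin\Ac$ and $x\in Q^*$, then by Lemma \ref{DEEP} every cube $Q_1$
with $x\in Q_1^*$ satisfies $\zeta(c_{Q_1})\ge3L-16\ge2L$ and
$\pi_{Q_1}=\pi_Q$. Hence $\tF=\pi_Q=F_Q$ near $x$. Consequently
$\Ec P-\tF=\sum_Q\theta_Q(F_Q-\tF)$ has norm at most $C\ve$, and (iii)
follows from \eqref{reg}.
\end{proof}

\section{Nearly optimal interpolants in the space $\CM$}

\begin{proof}[Proof of Theorem \ref{MAIN}]
It suffices to obtain the factor $1+C\ve$ for $\ve$ as in Section 4. Let
$X$, $Z$ and $\Ec$ be given by Theorem \ref{DISC}. We first express two
kinds of norms as maxima of linear functionals.

Let $S$ be one of the sets of Theorem \ref{FK}(ii), and let $f_0:S\to\R$.
By Whitney's theorem, $\|f_0\|_{S,\sigma}$ is within a factor $C$ of
$$
\min\bigl\{\max\{\|P\|_S,\|u\|_\infty\}:\
P_x(x)+\sigma(x)u(x)=f_0(x),\ x\in S\bigr\}.
$$
Replace the maximum here by the sum of the squares of the functionals
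\eqref{func} and of the numbers $u(x)$. The minimum becomes a positive
definite quadratic form in $f_0$, which is within a factor $C$ of
$\|f_0\|_{S,\sigma}^2$. By linear algebra, $C$ operations suffice to
compute this form and to write it as a sum of squares of linear
functionals. Doing this for all the sets $S$, we obtain at most $CN$
functionals $\xi_i$, each involving at most $C$ points, such that
\begin{equation}\label{xi}
C^{-1}\|f_0\|_{E,\sigma}\le\max_i|\xi_i(f_0)|\le C\|f_0\|_{E,\sigma}
\qquad\text{for all }f_0:E\to\R .
\end{equation}
The case $f=0$ is trivial, so we may rescale $f$ to have
$\max_i|\xi_i(f)|=1$. Then $M_0:=\|f\|_{E,\sigma}$ lies in $[C^{-1},C]$.

Next, for $z\in Z$ let $Y_z$ be the set of vectors $y\in\ve\Z^\nu$ such
that $\|y\|_\infty\le A+1$ and
$$
\langle y,v\rangle\le|v|_z+\nu\ve\qquad
\text{for all }v\in\ve\Z^\nu\text{ with }\|v\|_\infty=1 .
$$
It is computed in $C\ve^{-2\nu}$ operations. It contains the rounding to
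$\ve\Z^\nu$ of every vector in the dual unit ball of $|\cdot|_z$. Also,
the test vectors $v$ form an $\ve$-net of the unit sphere of
$\|\cdot\|_\infty$. Therefore
\begin{equation}\label{dual}
\Bigl|\max_{y\in Y_z}\langle y,v\rangle-|v|_z\Bigr|\le C\ve\|v\|_\infty,
\qquad v\in\R^\nu .
\end{equation}

Let $V:=W(X)\times\R^E$ with the norm $\max\{\|P\|_X,\|u\|_\infty\}$. We
obtain a $C$-maximizer for $V$ by using Theorem \ref{MAX} in the first
factor and taking signs in the second. It is constructed with work
$C\ve^{-C}N\log N$, and a call costs $C\ve^{-C}N$. For $v=(P,u)\in V$
define the residual $f_v:=f-(\Ec P)|_E-\sigma u$ and put
$$
\Phi(v):=\max\Bigl\{
\max_{z\in Z,\,y\in Y_z}\langle y,J_z(\Ec P)\rangle,\ \
\|u\|_\infty,\ \ \frac{\|P\|_{\Gamma(X)}}{C_2},\ \
\frac1\ve\max_i|\xi_i(f_v)|\Bigr\}.
$$
This is the maximum of at most $C\ve^{-C}N$ affine functions, each
involving at most $C$ coordinates. We compute their coefficients once. By
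Theorem \ref{DISC}(i) and \eqref{xi}, their linear parts have norm at most
$C/\ve$. Moreover $\Phi(0)=1/\ve$, and by Lemma \ref{PAIRS}
\begin{equation}\label{coerc}
\|v\|\le C\Phi(v),\qquad v\in V .
\end{equation}

Let us estimate the minimum of $\Phi$. Write $f=F_0|_E+\sigma u$ with
$\|F_0\|\le M_0+\ve$ and $\|u\|_\infty\le M_0+\ve$. Let $P$ be the field
given by Theorem \ref{DISC}(iii) for $F_0$. The residual of $(P,u)$ is
zero, so by \eqref{dual}
$$
\min\Phi\le\Phi(P,u)\le M_0+C\ve .
$$

Apply Lemma \ref{DESC} with $\Lambda=R=C/\ve$ and $\tau=\ve$. It takes
$C\ve^{-9}\log(N/\ve)$ steps of cost $C\ve^{-C}N$ each, and returns a
point $v=(P,u)$ with
$$
\Phi(v)\le M_0+C\ve .
$$
By \eqref{coerc}, $\|P\|_X\le C$. Hence Theorem \ref{DISC}(ii),
\eqref{dual} and \eqref{xi} give
$$
\|\Ec P\|\le\Phi(v)+C\ve,\qquad\|u\|_\infty\le\Phi(v),\qquad
\|f_v\|_{E,\sigma}\le C\ve .
$$

Finally, apply Theorem \ref{FK}(i) to the residual $f_v$. We obtain a
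function $G$ with $\|G\|\le C\ve$ and $|G-f_v|\le C\ve\sigma$ on $E$. Put
$$
F:=\Ec P+G .
$$
On $E$ we have $F-f=(G-f_v)-\sigma u$. So $F$ satisfies \eqref{fit} with
the computed number $M:=\Phi(v)+C\ve$. Since $M_0\ge C^{-1}$, we have
$M\le(1+C\ve)M_0$.

Every stage above uses work at most $C\ve^{-C}N\log N$ and storage at most
$C\ve^{-C}N$. A query $x$ is answered by adding $J_x(\Ec P)$ and $J_xG$,
which takes $C\log(N/\ve)$ operations.
\end{proof}

\begin{remark}
We have not tried to minimize the exponent of $1/\ve$, and the constants
are too large for practical use. The term $2\nu$ in the exponent arises
only from the approximation \eqref{dual}. That step is unnecessary for the
norm $\sup_x\max_{|\alpha|\le m}|D^\alpha F(x)|$, where one can take for
$Y_z$ the coordinate vectors and their negatives. It would be interesting
to find the best dependence on $\ve$ compatible with work of order
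$N\log N$.
\end{remark}

\end{document}
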